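\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{url,hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\begin{document}
\title{Infinitely many topology changes in 5d Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Ricci flow through singularities, starting at a smooth closed 5-manifold, can change its topology infinitely often in finite time. Our flows are smooth at almost every time, and switch between $S^5$ and $S^2\times S^3$ along a prescribed sequence of times that accumulates at a neckpinch.
\end{abstract}
\maketitle

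\section{Introduction}

In \cite[Section 13.2]{Per}, Perelman suggested that Ricci flow can be continued through its singularities without any surgery parameters. In dimension 3, such a flow has been constructed by Kleiner-Lott \cite{KL1}, and it is unique by Bamler-Kleiner \cite{BK}. A basic question is whether its singularities can accumulate. Choi-Haslhofer \cite{CH} showed that an accumulation of spherical singularities is exactly what it takes for ancient ovals to appear among the blowup limits. The set of singular times has Minkowski dimension at most $1/2$ by \cite{KL2}, and vanishing $1/2$-dimensional Hausdorff measure by Li \cite{Li}, who conjectures that it is finite. For the mean curvature flow of mean convex surfaces, finiteness has recently been proved by Fang-Han-Wang \cite{FHW}. In any case, if one disregards components diffeomorphic to $S^3$, then by the prime decomposition theorem a 3-dimensional flow changes its topology only finitely many times. In this paper, we prove that from dimension 5 on neither the number of singular times nor the number of topology changes needs to be finite.\\

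We describe our flows as Ricci flow spacetimes in the sense of \cite{KL1}. Such a spacetime is a manifold $\M$ with a time-function $\mathfrak{t}$, a vector field $\partial_{\mathfrak{t}}$ with $\partial_{\mathfrak{t}}\mathfrak{t}=1$, and a metric $g$ on the time-slices $\M_t$, such that $\mathcal{L}_{\partial_{\mathfrak{t}}}g=-2\Ric$. By a \emph{Ricci flow through singularities} we mean a Ricci flow spacetime over a compact time interval, with closed initial time-slice, such that:
\begin{enumerate}[(R1)]
\item The function $|\Rm|$ is proper on $\M$.
\item The scalar curvature is bounded below by its initial minimum, and $\M$ is $\kappa$-noncollapsed below some fixed scale.
\item For every bounded solution $u$ of the heat equation on $\M_{[s,s']}$, the quantities $\sup_{\M_t}|u|$ and $\sup_{\M_t}|\nabla u|$ are nonincreasing in $t$.
\end{enumerate}
The first condition says that points are missing only where the curvature blows up, and implies $0$-completeness in the sense of \cite{BK}. The third one says that the heat flow does not see the missing points. We call a time $t$ \emph{regular} if $\M_t$ is a closed manifold, and \emph{singular} otherwise. Our main result is the following:

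\begin{theorem}\label{thm_main}
There exist a metric $g_0$ of positive scalar curvature on $S^1\times S^2\times S^2$, whose Ricci flow first becomes singular at a time $T$, and a time $t_0>T$, with the following property. For every sequence $t_0>t_1>t_2>\ldots$ with limit $T$ there is a Ricci flow through singularities $\M$ over $[0,t_0]$, starting at $g_0$, such that:
\begin{enumerate}[(a)]
\item The set of regular times is open and has full measure.
\item The times $t_1,t_2,\ldots$ are singular. At each singular time $t>T$, the metric completion of $\M_t$ adds at most two points.
\item If $t\in(t_{j+1},t_j)$ is regular, then $\M_t$ is diffeomorphic to $S^5$ if $j$ is odd, and to $S^2\times S^3$ if $j$ is even.
\end{enumerate}
\end{theorem}

Taking the product with a flat torus, we obtain flows with infinitely many topology changes in every dimension $n\geq 5$. Since the sequence is arbitrary, the set of times at which the topology changes can have Minkowski dimension one. Moreover, different sequences give different flows, so the continuations of a single smooth closed Ricci flow depend on infinitely many parameters.

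Nonuniqueness after a singularity has been established by Angenent-Knopf \cite{AK2} for complete noncompact flows in dimensions $n\geq 5$, and has been announced by Adams \cite{Ada} for closed flows in dimension 4; see also Deruelle-Ozuch-Schulze \cite{DOS} for nonselfsimilar flows out of cones. In the examples from \cite{AK2,Ada} the topology changes at most once.\\

The proof exploits the instability of the Ricci-flat cone over $S^2\times S^2$, which underlies B\"ohm's Einstein metrics \cite{Boh} and the constructions in \cite{AK2,AK3}. At time $T$ a neck with cross-section $S^2\times S^2$ pinches. Each of the two resulting ends can be closed by collapsing either factor, and the choice is recorded by the sign of the difference $w$ of the squared radii. Although the flow is a system, $w$ solves a scalar linear equation, so its number of zeros is monotone. Using the Borsuk-Ulam theorem, we find approximate flows, starting at time $T$, in which $w$ loses one zero at each of the times $t_N,\ldots,t_1$. This way of prescribing the drops of the zero number goes back to Brunovsk\'y-Fiedler \cite{BF}.

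The main difficulty is to send $N\to\infty$. The initial values of $w$ tend to zero, so the limit could be a flow with $w\equiv 0$, which has two singular points at all later times and never changes its topology. We exclude this by a lower bound for $w$ that depends on the number of its sign changes, but not on its initial size (Proposition \ref{prop_inst}). This can be viewed as a nonlinear version, for sign-changing solutions, of the instantaneous blowup found by Baras-Goldstein \cite{BG} for the heat equation with a supercritical inverse square potential.\\

Finally, let us point out what we do not prove. We do not exclude further singular times between the $t_j$, although by (a) and (c) these form a null set and leave the topology unchanged. We do not claim that our flows are limits of smooth closed Ricci flows, or that they satisfy the canonical neighborhood assumption from the 3-dimensional theory. Also, since Ricci-flat cones of dimension at most 4 are flat, our method says nothing about dimensions 3 and 4.

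\section{Notation and preliminaries}\label{sec_prelim}

Let $\gamma$ be the round metric on $S^2$ with $\Ric=3\gamma$. We consider doubly warped products
\[
g=dx^2+a(x,t)^2\gamma+b(x,t)^2\gamma
\]
over an interval or a circle. In this normalization, the Ricci-flat cone is given by $a=b=x$. We write
\[
\alpha=a_x,\quad \beta=b_x,\quad H=\frac{2\alpha}{a}+\frac{2\beta}{b},\quad |A|^2=\frac{2\alpha^2}{a^2}+\frac{2\beta^2}{b^2},\quad J=\int_0^x|A|^2\,dx,
\]
and use the time vector field $\partial_{\mathfrak{t}}=\partial_t+(H+J)\partial_x$. Since $\Ric(\partial_x,\partial_x)=-H_x-|A|^2$, the radial part of the Ricci flow equation then holds automatically, and the remaining part is
\begin{equation}\label{eq_rf}
\Box\log a=-\frac{3}{a^2},\qquad \Box\log b=-\frac{3}{b^2},\qquad\text{where}\quad \Box=\partial_{\mathfrak{t}}-\Delta=\partial_t-\partial_x^2+J\partial_x.
\end{equation}
Every doubly warped Ricci flow can be written in this form, and at any given time we can place the origin $x=0$ at any point. We will work with the quantities
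\begin{gather*}
\rho=\sqrt{ab},\qquad v=\rho_x,\qquad U=\log (b/a),\qquad w=b^2-a^2=2\rho^2\sinh U,\\
\sigma=a+b,\qquad q=a^2+b^2,\qquad Q=\alpha^2+\beta^2.
\end{gather*}
From \eqref{eq_rf} and the commutator identity $\Box f_x=(\Box f)_x-|A|^2f_x$ we get
\begin{equation}\label{eq_alpha}
\Box a^2=-6-4\alpha^2,\qquad \Box\alpha=-\frac{2\alpha\alpha_x}{a}+\Big(\frac{3-\alpha^2}{a^2}-\frac{2\beta^2}{b^2}\Big)\alpha,
\end{equation}
and likewise with the two factors interchanged. It follows that
\begin{equation}\label{eq_w}
\Box w=4(\alpha^2-\beta^2)=-4\frac{\sigma_x}{\sigma}w_x+4\Big(\frac{\sigma_x}{\sigma}\Big)^2w
\end{equation}
and
\begin{equation}\label{eq_Q}
\Box Q+HQ_x=(3-Q)|A|^2-2\Big(\alpha_x-\frac{\alpha\beta}{b}\Big)^2-2\Big(\beta_x-\frac{\alpha\beta}{a}\Big)^2.
\end{equation}
All flows in this paper satisfy $Q\leq 3$. Where $\alpha,\beta>0$ we can use $y=\log\rho$ as a coordinate. Then $e^{2y}\Box=e^{2y}\partial_t-v^2\partial_y^2-3\cosh U\,\partial_y$, and the flow takes the form
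\begin{equation}\label{eq_sys}
\begin{aligned}
e^{2y}U_t&=v^2U_{yy}+3\cosh U\, U_y+6\sinh U,\\
e^{2y}v_t&=v^2v_{yy}+(3\cosh U-2v^2)v_y+\big(3\cosh U-3U_y\sinh U-(3+U_y^2)v^2\big)v.
\end{aligned}
\end{equation}
Note that $2v=\alpha e^{U/2}+\beta e^{-U/2}$, and that
\begin{equation}\label{eq_bounds}
|U_y|\leq 2,\qquad v^2\leq \tfrac32\cosh U,\qquad \Box\rho^2\leq -6,\qquad \Box\rho^{-1}>0.
\end{equation}

We use standard parabolic theory \cite{Lie} in the following two forms.
\begin{enumerate}[(E1)]
\item Suppose that $a,b\geq r$ on $[-\ell,\ell]$ at time $s$. As long as $a,b\geq r/2$ on $[-\ell,\ell]$, we have $a,b\geq r/4$ on its $r/8$-neighborhood, and there $|a_t-a_{xx}|+|b_t-b_{xx}|\leq C$. Since $a$ and $b$ are Lipschitz in $x$, mollification shows that they change by at most $C\sqrt{t-s}$. Hence, $a,b\geq r/2$ on $[-\ell,\ell]$ for a time that depends only on $\ell$ and $r$, and equals $cr^2$ if $\ell=0$. During this time we have estimates for all derivatives, which hold up to time $s$ if the derivatives are bounded at time $s$.
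\item Where $|U|$ is bounded and $v$ is bounded away from zero, \eqref{eq_sys} is uniformly parabolic with bounded coefficients by \eqref{eq_bounds}. Thus, the Krylov-Safonov and Schauder estimates give local bounds for all derivatives of $U$ and $v$.
\end{enumerate}

Next, we describe the neckpinch, which is of the kind studied in \cite{AK1}. Let $g_0$ be given by $a=b=1+\Lambda(1+\cos(x/L))$ on $\R/2\pi L\mathbb{Z}$, where $1\ll\Lambda\ll L$. Then $R>0$, $|\rho_x|\leq 1$ and $\rho^2\leq 1+d^2$, where $d$ is the distance from the neck $x=\pi L$. The Ricci flow preserves the reflection symmetry and the condition $a=b$. By \eqref{eq_alpha} it also preserves the bound $|\rho_x|\leq 1$ and the monotonicity of $\rho$ between the neck and the bump. If we place the origin at the neck and pass to the universal cover, then $\Box(\rho^2-1-x^2+4t)\leq -2xJ\leq 0$. Hence, the flow becomes singular at a time $T\leq 1/4$.

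From now on we place the origin at the bump, and \emph{we shift time so that the flow starts at $-T$ and becomes singular at $0$}. By (E1) we have $\min\rho\to 0$ as $t\nearrow 0$, while $\rho(0,t)\geq\Lambda$. Cut the circle at the neck, and extend $\rho(\cdot,t)$ to $\R$ by its minimum. This function is even, 1-Lipschitz and nonincreasing in $|x|$. If $\limsup_{t\nearrow 0}\rho(\ell,t)>0$, then by (E1) it converges smoothly on $[-\ell,\ell]$ to a positive limit. Since the volume is bounded, we infer that $\rho(\cdot,t)$ converges uniformly to a function $\rho_*$, and smoothly on compact subsets of $\{\rho_*>0\}$. This set is an interval $(-L_*,L_*)$, possibly infinite, and $\rho_*\to0$ at both of its ends. On this interval $|\rho_*'|\leq 1$, and by the strong maximum principle $\rho_*'(x)\neq 0$ for $x\neq0$.\\

Finally, we say that a function has \emph{at most $j$ sign changes} if there are no $j+2$ increasing points at which it takes nonzero values of alternating sign. This property passes to pointwise limits. Let $V$ solve a homogeneous linear parabolic equation with smooth coefficients in one space variable.
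\begin{enumerate}[(Z1)]
\item Suppose that $V(\cdot,0)\not\equiv0$ has at most $N$ sign changes, and that $V$ satisfies Neumann conditions on a smoothly moving compact interval. Then for $t>0$ the number $Z(t)$ of zeros of $V(\cdot,t)$ in the closed interval is at most $N$ and nonincreasing. Moreover, $Z(s)>Z(s')$ if $V$ has a multiple zero at some time in $(s,s')$, in particular if it vanishes at an endpoint. See \cite{Ang,Lou}.
\item Suppose that $V\not\equiv 0$ is defined on an open interval, possibly moving, and has at most $j$ sign changes at all times in an open interval $I$. Then for some $x_0$ and some subinterval $I'\subset I$, it has a strict sign on $\{x\leq x_0\}\times I'$.
\end{enumerate}
To see (Z2), choose a time and points $x_0<\ldots<x_k$ at which $V$ takes nonzero values of alternating sign, with $k$ maximal. These signs persist at nearby times, so by maximality $V$ does not change sign to the left of $x_0$. Now apply the strong maximum principle.

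\section{The proofs}

We first construct approximate flows, then study their limits, and then establish the instability estimate.

Fix $0<\ell<L_*/3$. We call $\{|x|\leq 2\ell\}$ the \emph{core}, and $\{x\leq-\ell\}$ and $\{x\geq\ell\}$ the left and right \emph{arm}. Everything we prove for the left arm also holds, after reflection, for the right arm, and also with the two factors interchanged.

For $N$ large choose nonzero functions $\varphi_0,\ldots,\varphi_N\geq0$, smooth and supported in disjoint subintervals of $(-\ell,\ell)$, such that $\sum_i\|\varphi_i\|_{C^N}\leq 1/N$. For $\eps$ small choose a smooth even function $\rho_\eps$ on a compact interval, which agrees with $\rho_*$ on $\{\rho_*\geq2\eps\}$, satisfies $0<|\rho_\eps'|\leq 1$ for $x\neq0$, equals $\eps$ at the endpoints, and has slope $\pm1$ near them. For $\omega\in S^N\subset\R^{N+1}$ define initial data at time $0$ by
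\[
ab=\rho_\eps^2,\qquad w=\textstyle\sum_i\omega_i\varphi_i.
\]
We solve \eqref{eq_rf} on an unknown interval $[x_-(t),x_+(t)]$, with the free boundary conditions
\begin{equation}\label{eq_bc}
ab=\eps^2,\qquad (\alpha,\beta)=\mp\sqrt{2/q}\,(b,a)\qquad\text{at } x=x_\pm(t).
\end{equation}
In particular, $Q=2$ and $w_x=0$ at the boundary. Near the boundary the initial metric is the static cone, so all compatibility conditions hold.

\begin{prop}\label{prop_approx}
There are $r_0>0$ and $0<\tau\leq r_0^2$, such that for $N$ large and $\eps$ small this problem has a unique smooth solution on $[0,\tau]$, which depends continuously on $\omega$. With constants independent of $N,\eps,\omega$, the following holds:
\begin{enumerate}[(i)]
\item We have $Q\leq 3$ and $|w|\leq 1/N+12t$. On the core $a,b\geq r_0$, and all derivatives are bounded.
\item On the left arm $\alpha,\beta>0$. Moreover, if $\eps\leq r/4$, then $\alpha\geq c(r)$ at all points of the left arm where $b\geq r$ and $a^2+t\geq r^2$.
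\item If $4\eps^2\leq s$, then $\alpha+\beta\geq c(s)$ on the left arm for $t\geq s$.
\end{enumerate}
\end{prop}

\begin{proof}
For short time existence, differentiate \eqref{eq_rf} in $x$. This gives a system for $(\alpha,\beta)$ with the heat operator as principal part, and with Dirichlet data from \eqref{eq_bc}. The functions $a,b$ are recovered by integration from their values at $x=0$. These values obey the ODEs given by \eqref{eq_rf}, and the endpoints obey $x_\pm'=-(ab)_t/(ab)_x$, where $(ab)_x\neq 0$ by \eqref{eq_bc}. Now map $[x_-,x_+]$ affinely to $[0,1]$, reparametrize time, and subtract from $(\alpha,\beta)$ the affine function with the same boundary values. We obtain the heat equation with zero Dirichlet data, coupled to finitely many ODEs, with a right hand side that is a smooth map from $C^1$ to $C^0$. Thus, the usual contraction argument gives a unique solution. It is smooth, depends continuously on the data, and exists as long as $a,b$ and $x_+-x_-$ stay bounded and away from zero and $(\alpha,\beta)$ stays bounded in $C^1$.

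The bounds for $Q$ and $w$ follow from \eqref{eq_Q} and \eqref{eq_w} by the maximum principle, since $|\Box w|\leq12$. By (E1) we get the bounds on the core for a uniform time $\tau$. After decreasing $\tau$ we also have $\alpha,\beta\geq c$ at $x=-\ell$, and then $\alpha,\beta>0$ on the left arm by \eqref{eq_alpha}. In the coordinate $y$ the boundary conditions read $U_y=-2\tanh U$ and $v=\sqrt{\cosh U}$ at $y=\log\eps$. For fixed $\eps$ the function $U$ is bounded, so by \eqref{eq_sys} and the maximum principle $v\geq c(\eps)$. The estimates in (E2) now hold up to the boundary: first $U$ and $v$ are H\"older continuous, and then the Schauder estimates apply to $U$ and to $v$ in turn. Hence, the solution exists on $[0,\tau]$.\\

To finish the proof of (ii), consider
\[
\psi=1-\frac{r}{4b}-\frac{r}{4\sqrt{a^2+t}},\qquad \underline{\alpha}=\theta e^{-Kt}\psi,\qquad K=2+\frac{96}{r^2},
\]
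where $\theta=\theta(r)<1$ is small. Then $\alpha>\underline{\alpha}$ on the parabolic boundary of the left arm. Indeed, where $\psi>0$ we have $\rho>r/2$ if $t=0$, and $b>\eps$, hence $\alpha\geq1$, if $x=x_-$. By \eqref{eq_alpha} we have
\[
\Box\Big(-\frac1b\Big)=\frac{\beta^2-3}{b^3},\qquad \Box\Big(-\frac{1}{\sqrt{a^2+t}}\Big)\leq\frac{\alpha^2-5/2}{(a^2+t)^{3/2}}.
\]
At a first touching point $0<\alpha<1$, so $\Box\psi\leq 0$ and $\Box\alpha\leq\Box\underline{\alpha}\leq -K\alpha$. On the other hand, there $b\geq r/4$ and $|\alpha_x|\leq\theta|\psi_x|\leq1$, so \eqref{eq_alpha} gives $\Box\alpha\geq-(1+96/r^2)\alpha$. This contradiction shows that $\alpha>\underline{\alpha}$, and proves (ii).

For (iii), let $F=\alpha+\beta-Q/2$, so that $(\alpha+\beta)/8\leq F\leq\alpha+\beta$. Where $F\leq 1/32$ we have $\alpha,\beta\leq1/4$, and therefore
\[
\Box\Big(\alpha-\frac{\alpha^2}{2}\Big)=(1-\alpha)\Box\alpha+\alpha_x^2\geq\frac{(1-\alpha)(3-\alpha^2)-\alpha}{a^2}\,\alpha-\frac{2\alpha\beta^2}{b^2}\geq\frac{\alpha}{a^2}-\frac{\beta}{b^2}.
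\]
Adding the corresponding inequality for $\beta$, we see that $\Box F\geq0$ there. By \eqref{eq_bounds} and the maximum principle it follows that $F\geq\theta(\rho^2+6t-s)$ for some small $\theta=\theta(s)>0$. This proves the proposition.
\end{proof}

\bigskip

On the part of the left arm where $\rho\geq r$, the functions $a$ and $b$ are bounded above and below by (i), and so $v$ is bounded below by (ii). Hence, by (E2), every sequence of approximate flows with $\eps\to0$ has a subsequence that converges smoothly on the sets $\{\rho\geq r\}$, up to time $0$. Here $N$ and $\omega$ may vary. We call any such limit a \emph{limit solution}. At each time $t\in[0,\tau]$ it is defined on an open interval, at both ends of which $\rho\to0$, and it inherits (i)--(iii). By a diagonal argument, the class of limit solutions is sequentially compact.

\begin{prop}\label{prop_limit}
For every limit solution, $w(\cdot,t)$ has limits $m_-(t)$ and $m_+(t)$ at the two ends, locally uniformly in $t\in(0,\tau]$. The functions $m_\pm$ are continuous. Along any sequence of approximate flows or limit solutions that converges to a limit solution, the end values of $w$ converge to $m_\pm$ locally uniformly.

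Moreover, on the open set of times where $m_-\neq0$ the Ricci flow spacetime extends smoothly over the left end. The extension collapses the first factor if $m_->0$, and the second factor if $m_-<0$.
\end{prop}

\begin{proof}
Let $t\geq\delta^2$, and consider the part $\{\rho\leq r\}$ of the left arm. Where $b\geq\delta$, we have $a\leq r^2/\delta$, and $0<db/da\leq C(\delta)$ by (ii). Since $b$ is monotone, the oscillation of $b^2$ is thus at most $\delta^2+C(\delta)r^2$. The same holds for $a^2$. This uniform modulus of continuity at the end, together with smooth convergence away from it, proves the first part.

Now suppose that $m_->0$ at some time. For nearby times and $0<a\leq a_1\ll1$ we have $b\geq c$, and hence $\alpha\geq c$. Using $a$ as coordinate, and setting $e=\sqrt3-\alpha\geq0$, we can rewrite \eqref{eq_alpha} as
\begin{align*}
e_t&=\mathcal{E}e+\frac{2\alpha\beta^2}{b^2},\qquad\text{where}\quad \mathcal{E}=\alpha^2\partial_a^2+\frac{3-\alpha^2}{a}\partial_a-\frac{\alpha(\sqrt3+\alpha)}{a^2},\\
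\beta_t&=\alpha^2\beta_{aa}+\Big(\frac{3+\alpha^2}{a}-\frac{2\alpha\beta}{b}\Big)\beta_a-\Big(\frac{2\alpha^2}{a^2}-\frac{3-\beta^2}{b^2}\Big)\beta.
\end{align*}
If $\theta>0$ is small, then both spatial operators map $a^{\pm\theta}$ to at most $-ca^{\pm\theta-2}$. We compare with
\[
K(t-s)^{-2}f(a)+\delta a^{-\theta},
\]
where $s$ is a slightly earlier time, $K$ is large, $\delta\searrow0$, and $f\geq a^2/2$. Since $e,\beta\leq 2$, at a touching point we have $a\leq2K^{-1/2}(t-s)$, so the time derivative of the barrier is smaller in absolute value than $a^{-1}$ times its first term. Taking $f=a^\theta$, we thus obtain $e+\beta\leq Ca^\theta$. Next, for $f=a^2-a^{2+\theta/2}$ the formula $\mathcal{E}a^p=(3(p-2)(p+1)+O(e))a^{p-2}$ gives $\mathcal{E}f\leq-ca^{\theta/2}$, after decreasing $a_1$. The source term is $O(a^{2\theta})$, so a second comparison yields $e\leq Ca^2$.

Therefore $k=e/a^2$ and $B=\log b$ are bounded. Writing $\Delta_d$ for the radial Laplacian on $\R^d$, they satisfy
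\begin{align*}
B_t&=\alpha^2\Delta_3B+(\sqrt3+\alpha)k\,aB_a-3\exp(-2B),\\
k_t&=\alpha^2\Delta_5k+(\sqrt3+\alpha)k\,ak_a+(2\sqrt3+\alpha)k^2+2\alpha^3(B_a/a)^2,
\end{align*}
where $\alpha=\sqrt3-a^2k$ is continuous. Since $a^{-1/2}$ is a supersolution for the second and first order parts, the origin is removable for bounded solutions. Hence, $B\in W^{2,1}_p$ for all $p<\infty$. Then $B_a/a\in L^p$, and so $k\in W^{2,1}_p$. Applying the Schauder estimates to the two equations in turn, we see that $B$ and $k$ are smooth functions of $(a^2,t)$. Thus, the metric $\alpha^{-2}da^2+a^2\gamma+b^2\gamma$ extends smoothly over $\{0\}\times S^2\subset\R^3\times S^2$. So does the time vector field, since $\partial_{\mathfrak{t}}a=\alpha\alpha_a+2\alpha^2B_a-(\sqrt3+\alpha)ak$ is smooth and odd in $a$.
\end{proof}

\bigskip

For the instability estimate we need three lemmas. The first one says that a large asymmetry at a single point forces the end to close up. Set $\eta=4^{-5}/48$.

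\begin{lemma}\label{lem_persist}
Suppose that at time $s$ a limit solution satisfies $b\geq r$ and $a^2\leq\eta r^2$ at some point of the left arm, where $r\leq r_0$ and $s+r^2/72\leq\tau$. Then $m_-\geq r^2/2$ on $[s+r^2/144,s+r^2/72]$.
\end{lemma}

\begin{proof}
Let $G=a^2+3(t-s)$ and $f=(r^2-b^2-18(t-s))_+$. Where $f>0$ we have $\Box f=4\beta^2-12\leq0$, and hence
\[
\Box(Gf^5)\leq-(3+4\alpha^2)f^5-20Gf^3f_x^2+20a\alpha f^4|f_x|\leq(\alpha^2-3)f^5\leq0.
\]
On the left arm $Gf^5$ is bounded, vanishes at $x=-\ell$, and by monotonicity is at most $\eta r^{12}$ at time $s$. Using the supersolution $\rho^{-1}$ at the end, we infer that $Gf^5\leq\eta r^{12}$ for $t\geq s$. On the stated time interval this gives $f\leq r^2/4$, and thus $b^2\geq r^2/2$.
\end{proof}

The second lemma is where the instability of the cone enters.

\begin{lemma}\label{lem_pos}
Let $\mathcal{P}=e^{2y}\partial_t-z\partial_y^2-3h\partial_y$, where $z,h$ are smooth and bounded, $h\geq1$ and $0<z\leq2h$. If $V>0$ satisfies $\mathcal{P}V\geq6V$ on $(-\infty,y_1]\times[s_1,s_2]$, then $V$ is unbounded. If moreover $z=h=1$, then $V$ is not $O(e^{-\kappa y})$ for any $\kappa\in\R$.
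\end{lemma}

\begin{proof}
Since $\mathcal{P}e^{-y}>0$, the comparison principle applies to subsolutions that grow slower than $e^{-y}$. Fix $s\in(s_1,s_2)$. Comparing with a small multiple of the subsolution $e^{2y}+6(t-s_1)-3(s-s_1)$, we get $V\geq c>0$ for $t\geq s$. Hence $\mathcal{P}V\geq6c$. Since $\mathcal{P}\log(1+6(t-s)e^{-2y})\leq6h$, the function $V$ dominates a small multiple of this logarithm, and so it is unbounded.

Now let $z=h=1$. The function $\phi(\xi)=e^{-3\xi/2}\cos\xi$ satisfies $\phi''+3\phi'+6\phi=\frac{11}{4}\phi$. Hence, for $Y\ll 0$, the function $\exp(e^{-2Y-\pi}(t-s))\phi(y-Y)$ is a subsolution for $\mathcal{P}-6$ on $|y-Y|\leq\pi/2$, with zero boundary values. This yields $V(Y,s_2)\geq c\exp(e^{-2Y-\pi}(s_2-s))$, with $c>0$ independent of $Y$.
\end{proof}

\begin{lemma}\label{lem_heat}
Let $V_t=V_{xx}$ on $\R^2$, with $|V|\leq Ce^{-\kappa x-\lambda t}$ and $\kappa^2+\lambda=1$. If $V(\cdot,t)$ has finitely many sign changes for each $t$, then $V\equiv0$.
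\end{lemma}

\begin{proof}
The bounded function $W=e^{\kappa x+\lambda t}V$ solves $W_t=W_{xx}-2\kappa W_x+W$. Its Fourier transform is therefore supported at the two points $\pm(1,-2\kappa)$, and so $W=c_1\cos(x-2\kappa t+c_2)$. The assumption on sign changes forces $c_1=0$.
\end{proof}

Combining the last two lemmas, we obtain a Liouville theorem in an exterior region, with no condition at the inner boundary.

\begin{prop}\label{prop_liouville}
Let $(U,v)$ be a solution of \eqref{eq_sys} on $\{y>0\}\times\R$, such that $U$ is bounded, $|U_y|\leq2$, $\inf v>0$ and $v^2\leq\frac32\cosh U$. If $U$ has at most $j$ sign changes at all times, then $U\equiv0$.
\end{prop}

\begin{proof}
The system is invariant under the rescalings $(y,t)\mapsto(y+Y,e^{2Y}t+s)$. By (E2), any sequence of rescalings with $Y\to\infty$ subconverges smoothly to a solution on $\R^2$. By (Z2) and Lemma \ref{lem_pos}, every such limit has $U\equiv0$. Choosing the rescalings so that the limit attains the value $\liminf_{y\to\infty}\inf_tv$ as its minimum, we see from the reaction term $3v(1-v^2)$ that this value is at least $1$. In the same way, $\limsup_{y\to\infty}\sup_t v\leq1$. Thus, $U\to0$ and $v\to1$ as $y\to\infty$, uniformly in $t$.

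Suppose towards a contradiction that $U\not\equiv0$ on $\{y>y_0\}$ for some $y_0>0$. For $K$ large consider the weight
\[
\Phi(y)=K\log(y-y_0)-(y-y_0)^2/K,
\]
and choose a point $(y_K,s_K)$ at which $|U|e^\Phi$ is at least half of its supremum over $\{y>y_0\}\times\R$. Let $\xi_K=y_K-y_0$ and $\kappa_K=\Phi'(y_K)$. Since $\xi_K\kappa_K=K-2\xi_K^2/K$, we have $\xi_K(1+|\kappa_K|)\geq K^{2/3}$. Hence, for any fixed $D$ and large $K$,
\[
\frac{|\Phi''(y)|}{(1+|\kappa_K|)^2}\leq\frac{4}{K^{1/3}}+\frac2K\qquad\text{whenever}\quad |y-y_K|\leq\frac{D}{1+|\kappa_K|}.
\]
In this range, and for all $t$, it follows that
\[
|U(y,t)|\leq(2+o(1))\,e^{-\kappa_K(y-y_K)}|U(y_K,s_K)|.
\]
We divide $U$ by $U(y_K,s_K)$, and pass to a subsequence.

If $|\kappa_K|\to\infty$, we rescale around $(y_K,s_K)$, with unit of length $|\kappa_K|^{-1}$ and unit of time $e^{2y_K}v(y_K,s_K)^{-2}\kappa_K^{-2}$. By (E2) the coefficients become constant, and we obtain a nonzero solution of $V_t=V_{xx}$ on $\R^2$ with $|V|\leq2e^{\pm x}$ and at most $j$ sign changes. This contradicts Lemma \ref{lem_heat}.

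If $\kappa_K\to\kappa\in\R$, then $y_K\to\infty$. Rescaling with $Y=y_K$ and $s=s_K$, we obtain a nonzero solution of $e^{2y}V_t=V_{yy}+3V_y+6V$ on $\R^2$ with $|V|\leq2e^{-\kappa y}$ and at most $j$ sign changes. This contradicts (Z2) and Lemma \ref{lem_pos}.
\end{proof}

\bigskip

We can now prove the key estimate. The point is that the constant does not depend on $N$ or on the size of $w(\cdot,0)$.

\begin{prop}\label{prop_inst}
For all $j\geq0$ and $s>0$ there is a constant $c=c(j,s)>0$ with the following property. Consider a limit solution such that $w(\cdot,0)\not\equiv0$, and such that for some $N$ the function $w$ has at most $N$ sign changes at all times. If $w$ has at most $j$ sign changes at all times in a compact interval $I\subset[s,\tau]$, then
\[
\max_I|m_\pm|\geq c\,|I|.
\]
\end{prop}

\begin{proof}
We first show that $w(\cdot,t)\not\equiv0$ for all $t$. Suppose that $w(\cdot,t_*)\equiv0$, and extend $w$ by zero for $t\geq t_*$. By \eqref{eq_w} this gives a solution of a linear equation $w_t=w_{xx}+O(1)w_x+O(1)w$ on $[-\ell,\ell]\times[0,\infty)$, which does not vanish identically. Let
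\[
\Phi=K\log(\ell^2-x^2)+K^2\log t,
\]
and let $(x_K,s_K)$ be a maximum point of $|w|e^\Phi$. At this point set $r_K=(\Phi_x^2+\Phi_t)^{-1/2}$ and $d_K=\ell-|x_K|$. Then $r_K^2\leq s_K/K^2$ and $r_K\leq Cd_K/K$, while nearby $|\Phi_{xx}|\leq CK/d_K^2$ and $|\Phi_{tt}|\leq CK^2/s_K^2$. Hence, after parabolic rescaling by $r_K^{-1}$, the functions $\Phi-\Phi(x_K,s_K)$ subconverge as $K\to\infty$ to some $\kappa x+\lambda t$ with $\kappa^2+\lambda=1$. So $w/w(x_K,s_K)$ subconverges to a nonzero solution of the heat equation on $\R^2$, which is bounded by $e^{-\kappa x-\lambda t}$ and has at most $N$ sign changes. This contradicts Lemma \ref{lem_heat}.\\

Now suppose that the estimate fails for a sequence of limit solutions and intervals $I_i$, say $\mu_i:=\max_{I_i}|m_-|=o(|I_i|)$. Let $I_i'$ be the first half of $I_i$, and on the left arm consider the set
\[
E_i=\big\{(\rho,t):\ \rho^2\leq|I_i|,\ t\in I_i',\ |U|\geq\log(1/\eta)\big\}.
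\]
At a point of $E_i$ the larger radius is at least $\rho$, and the square of the smaller one is at most $\eta\rho^2$. Hence, Lemma \ref{lem_persist} with $r=\rho$ shows that
\begin{equation}\label{eq_small}
\rho^2\leq2\mu_i\qquad\text{on } E_i.
\end{equation}
On the other hand, by the first step, (Z2) and Lemma \ref{lem_pos}, the function $U$ is unbounded near the left end during every subinterval of $I_i$. So $E_i$ contains a point whose time $\bar s_i$ lies in the middle third of $I_i'$.

Let $\nu_i=(\mu_i/|I_i|)^{1/2}\to0$. The function $\rho^2-\nu_i|t-\bar s_i|$ attains a positive maximum over $E_i$, say at $(r_i,s_i)$. By \eqref{eq_small} both $r_i^2$ and $|s_i-\bar s_i|$ are $o(|I_i|)$, and by maximality
\[
\rho^2\leq r_i^2+\nu_i|t-s_i|\qquad\text{on } E_i.
\]
Pass to the variables $\log(\rho/r_i)$ and $(t-s_i)/r_i^2$, which we again call $y$ and $t$. On every compact subset of $\{y>0\}\times\R$ we then have $|U|\leq\log(1/\eta)$ for large $i$, and thus $v\geq c(s)$ by Proposition \ref{prop_approx}(iii). By (E2), a subsequence converges to a solution that satisfies the assumptions of Proposition \ref{prop_liouville}. However, $|U(y,0)|\geq\log(1/\eta)-2y$ by \eqref{eq_bounds}, so in the limit $U\not\equiv0$. This is the desired contradiction.
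\end{proof}

\bigskip

It remains to choose the parameters and to assemble the spacetime.

\begin{proof}[Proof of Theorem \ref{thm_main}]
In the shifted time we take $t_0=\tau$, and we are given a sequence $t_j\searrow0$. For $N$ large and $\eps$ small consider the map
\[
S^N\to\R^N,\qquad\omega\mapsto\big(w(x_-(t_j),t_j)\big)_{j=1,\ldots,N}.
\]
It is continuous by Proposition \ref{prop_approx}. It is odd, since replacing $\omega$ by $-\omega$ interchanges $a$ and $b$. By the Borsuk-Ulam theorem it has a zero. For the corresponding flow, (Z1) shows that the number of zeros of $w$ is at most $N$, and drops at each of the $N$ times $t_N,\ldots,t_1$. Hence, for $0\leq j<N$ it equals $j$ on $(t_{j+1},t_j)$. During this interval all zeros are therefore simple and interior, and the product of the two boundary values of $w$ has sign $(-1)^j$.

Sending $\eps\to0$, we obtain for each $N$ a limit solution with $w(\cdot,0)\not\equiv0$, such that $w$ has at most $N$ sign changes at all times, and at most $j$ sign changes for $t>t_{j+1}$ if $j<N$. By Propositions \ref{prop_limit} and \ref{prop_inst}, for $0\leq j<N$ we have
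\begin{equation}\label{eq_m}
\begin{gathered}
m_-(t_{j+1})=0,\qquad (-1)^jm_-m_+\geq0\ \text{ on } (t_{j+1},t_j),\\
\max_I|m_\pm|\geq c_j|I|\ \text{ for all compact intervals } I\subset(t_{j+1},\tau],
\end{gathered}
\end{equation}
where $c_j\in(0,1)$ is independent of $N$. Sending $N\to\infty$, we thus obtain a limit solution that satisfies \eqref{eq_m} for all $j$. Moreover, $|w|\leq12t$, and $a=b=\rho_*$ at time $0$.

Let $\M$ be the union of the smooth flow on $[-T,0)$, this limit solution, and the 2-spheres from Proposition \ref{prop_limit}. This is a smooth Ricci flow spacetime also across time $0$, since there \eqref{eq_rf} determines all time derivatives from $\rho_*$. A time $t>0$ is regular if and only if $m_-(t)m_+(t)\neq0$, which is an open condition. By \eqref{eq_m} and Lemma \ref{lem_persist}, every interval $I\subset(t_{j+1},\tau]$ contains a subinterval of length at least $c_j|I|/1000$ on which $m_-\neq0$, and likewise for $m_+$. So the zero sets of $m_\pm$ have no Lebesgue density points, which proves (a). If $m_-(t)=0$, then both radii tend to zero at the left end, which is at finite distance by Proposition \ref{prop_approx}(iii). Together with \eqref{eq_m} this gives (b). At a regular time in $(t_{j+1},t_j)$ the same factor collapses at both ends if $j$ is even, and different factors collapse if $j$ is odd. The time-slice is $S^3\times S^2$ in the first case, and $(D^3\times S^2)\cup(S^2\times D^3)=S^5$ in the second case. This proves (c).\\

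Finally, we verify (R1)--(R3). The function $q$ is smooth and positive on $\M$, and the sets $\{q\geq h\}$ are compact. Indeed, the sets $\{\rho\geq r\}$ are compact. If $\rho\to0$ along a sequence in $\{q\geq h\}$, then $\liminf|w|\geq h$, so by the bound $|w|\leq12t$ and Proposition \ref{prop_limit} the sequence subconverges to a point on one of the added spheres. The sectional curvatures of the two factors satisfy
\[
\frac{3-\alpha^2}{a^2}+\frac{3-\beta^2}{b^2}\geq\frac{6-Q}{q}\geq\frac3q,
\]
and so (R1) holds.

Next, using $\Box q=-12-4Q$ and $|\nabla q|^2\leq4Qq$ we compute for $k\geq1$ that
\begin{equation}\label{eq_q}
\Box q^{-k}\geq-12k(k-1)q^{-k-1}.
\end{equation}
In particular, $1/q$ is a proper supersolution, so the maximum principle holds on $\M$ for subsolutions that are bounded above. We claim that if $\Box P\leq-P^2$ on $\M_{[s,s']}$ and $P\leq P_0$ on $\M_s$ for a constant $P_0\geq0$, then $P\leq P_0$. To see this, note that $G=100q/(q-h)^2$ satisfies $\Box G>-G^2$ on $\{q>h\}$, so $P$ cannot touch $P_0+G$ from below. Sending $h\to0$ gives $P\leq P_0+100/q$. Given $\theta>0$, choose $k>1$ with $6k(k-1)<\theta$. Then by \eqref{eq_q} the function $G=\theta/q+\delta q^{-k}$ also satisfies $\Box G>-G^2$, and it exceeds $100/q$ where $q$ is small. Hence $P\leq P_0+G$, and the claim follows by sending $\delta\to0$ and then $\theta\to0$.

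Applying the claim to $-\frac25R$ we get $R\geq0$, and then the maximum principle gives the scalar curvature bound in (R2). If $\Box u=0$ and $|u|\leq1$, then $P=(8+u^2)|\nabla u|^2$ satisfies $\Box P\leq-|\nabla u|^4\leq-P^2/81$. So if $|\nabla u|$ is bounded at some time, then it stays bounded, and the maximum principle for $u$ and $|\nabla u|^2$ gives (R3).

For noncollapsing, note that on every time-slice $a$ and $b$ are bounded below on a fixed interval around $x=0$, and increase towards it. Suppose that $|\Rm|\leq r^{-2}$ on a ball $B(p,r)$, where $r$ is small. At all points of this ball with $a\leq r$ we then have $\alpha^2\geq2$, and likewise for $b$. Hence, $a,b\geq r/4$ on the second half of the radial segment of length $r/2$ that starts at $p$ in the direction of $x=0$. Thus, $B(p,r)$ has volume at least $\kappa r^5$. The verification of (R1)--(R3) also applies to products with flat tori. This concludes the proof of the theorem.
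\end{proof}

\bigskip

\end{document}
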